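\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\I}{\mathcal{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Qb}{\overline{\mathcal{Q}}}
\newcommand{\Ab}{\overline{A}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
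\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\MTSO}{MTSO}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Homology of congruence subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the mod $p$ cohomology ring of the level $p^m$ subgroup of the mapping class group, and that of the Torelli group, in large genus and in degrees up to $p-3$. As an application we show that in this range the $p$-torsion in the homology of the Torelli group is governed by the numerators of the Bernoulli numbers. For example, $H_{21}$ of the Torelli group contains an element of order $691$.
\end{abstract}

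\section{Introduction}

Representation stability has given good control over the homology of congruence subgroups. Church and Ellenberg \cite[Theorem D]{CE} used their regularity theorem for FI-modules to show that the integral homology of a congruence subgroup of $\GL_n(\Z)$ is assembled from that of its subgroups of explicitly bounded rank. Gan and Li \cite{GL} made the bound linear. Putman and Sam \cite{PS} proved a finite generation theorem in the same spirit for congruence subgroups of mapping class groups.

Such theorems say that the homology has a finite description, but they do not supply the description. The difficult part is the torsion at primes dividing the level. For the level $p^m$ subgroup of $\SL_n(\Z)$, the stable mod $p$ cohomology was computed in degrees less than $p-1$ by Randal-Williams \cite{RW}, following Lee--Szczarba \cite{LS} and Calegari \cite{Cal}. For mapping class groups it has, to our knowledge, been known only in degree $1$. In this paper we compute it in degrees up to $p-3$. The same argument computes the mod $p$ cohomology of the Torelli group, which is the congruence subgroup of level $0$.

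\para{Notation}
Fix a prime $p\geq 5$. Homology and cohomology have coefficients in $\F$ unless others are shown. Let $\Sigma_g$ be a compact oriented surface of genus $g$ with \emph{one boundary component}, and $\Mod_g$ its mapping class group. We write $\Mod_g(L)$ for the kernel of $\Mod_g\to\Sp_{2g}(\Z/L)$, and $\I_g$ for the Torelli group, the kernel of $\Mod_g\to \Sp_{2g}(\Z)$.

Let $V=H_1(\Sigma_g)$, identified with its dual by the intersection form. If $\{v_k\}$ and $\{v_k^\#\}$ are dual bases, then $\omega=\sum_k v_k\otimes v_k^\#$ is invariant. The Miller--Morita--Mumford classes are denoted $\kappa_i\in H^{2i}(\Mod_g)$, and $\F[\kappa]=\F[\kappa_1,\kappa_2,\ldots]$.

\para{Congruence subgroups}
Consider the exterior algebra on $\bw^3V$, with generators in degree $1$. For $a,b,c,d\in V$ put
\[D(a,b,c,d)=\sum_k (a\wedge b\wedge v_k)\cdot(v_k^\#\wedge c\wedge d),\]
and define the quadratic algebra
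\[R=\bw^*\big(\bw^3V\big)\big/\big(D(a,b,c,d)+D(a,c,b,d)\big).\]
The relation is the ``IH relation'' of \cite{GN}, and the generators will be the mod $p$ Johnson classes.

\begin{maintheorem}\label{main:level}
For $g$ sufficiently large and all $m\geq 1$, there is in degrees $\leq p-3$ an isomorphism
\[H^*(\Mod_g(p^m);\F)\cong R\otimes\bw^*(\Sym^2V)\otimes\F[x_2,x_6,x_{10},\ldots]\]
of algebras and of $\Sp_{2g}(\Z/p^m)$-modules. Here $\Sym^2V$ lies in degree $1$, and $x_j$ is an invariant class of degree $j$.
\end{maintheorem}

The group $\Mod_g(p^m)$ is the fundamental group of the aspherical moduli space of curves with a nonzero tangent vector and a full level $p^m$ structure. So Theorem~\ref{main:level} is an analogue of the Mumford conjecture at a prime dividing the level. The answer is very different from the rational one, which Putman \cite{PutQ} showed to be $\mathbb{Q}[\kappa_1,\kappa_2,\ldots]$. Modulo $p$, every $\kappa_i$ becomes a polynomial in classes of degree $1$, and a new family of polynomial generators appears.

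\para{The Torelli group}
Let $F$ be the homotopy fiber of $B\Mod_\infty^+\to B\Sp_\infty(\Z)^+$. The ring $R$ is naturally an $\F[\kappa]$-algebra (\S\ref{sec:ring}). Let $B_{2j}$ be the Bernoulli numbers, and say that $p$ divides $B_{2j}$ if it divides the numerator.

\begin{maintheorem}\label{main:torelli}
For $g$ sufficiently large, there is in degrees $\leq p-3$ an isomorphism of algebras and of $\Sp_{2g}(\Z)$-modules
\[H^*(\I_g;\F)\cong R\otimes_{\F[\kappa]}H^*(F;\F).\]
If $k\leq p-3$ and $p$ divides no $B_{2j}$ with $4j-3\leq k$, then in degrees $\leq k$ this ring is $R/(\kappa_1,\kappa_3,\kappa_5,\ldots)$.
\end{maintheorem}

\begin{maincorollary}\label{main:torsion}
Let $k\leq p-4$ and let $g$ be sufficiently large. The groups $H_i(\I_g;\Z)$ for $i\leq k$ are all free of $p$-torsion if and only if $p$ divides no $B_{2j}$ with $4j-3\leq k$. Otherwise the first $p$-torsion is in degree $4j-3$, for the least $j$ such that $p$ divides $B_{2j}$.
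\end{maincorollary}

Thus in large genus $H_{21}(\I_g;\Z)$ has $691$-torsion, $H_{29}(\I_g;\Z)$ has $3617$-torsion, and $H_{37}(\I_g;\Z)$ has both $283$-torsion and $617$-torsion. We know of no earlier example of odd torsion in the stable homology of the Torelli group.

\para{Additive structure}
Theorems \ref{main:level} and \ref{main:torelli} both come from the following structure theorem. Let $\QQ(V)$ be the free graded-commutative algebra on one copy of $\bw^sV$ in degree $2i+s-2$, for each $s\geq1$ and $i\geq 0$ with $2i+s>2$. The \emph{weight} of a monomial is the number of vectors occurring in it. Write $\QQ_w(V)$ for the part of weight $w$. Let $\Qb_w$ be its quotient by all monomials in which two of the $w$ vectors have been replaced by $\omega$.

\begin{maintheorem}\label{main:structure}
Let $(\HH,\Phi)$ be either the pair $\big(H^*(\I_g),H^*(F)\big)$, or the pair
\[\Big(\colim_n H^*(\Mod_g(p^n)),\ \ \colim_n H^*\big(\mathrm{fiber}(B\Mod_\infty^+\to B\Sp_\infty(\Z/p^n)^+)\big)\Big).\]
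For $g$ sufficiently large and $t\leq p-3$, there is a natural surjection $(\Phi\otimes\QQ(V))^t\to\HH^t$. The $w$-th graded piece of the resulting weight filtration of $\HH^t$ is $(\Phi\otimes\Qb_w)^t$.
\end{maintheorem}

The modules $\Qb_w$ have explicit resolutions by summands of tensor powers of $V$ (Proposition~\ref{pr:traceless}). It follows that for $k\leq p-3$ the dimension of $H^k(\Mod_g(p^m);\F)$ is eventually a polynomial in $g$ of degree $3k$, and does not depend on $m$.

\para{Earlier work}
In degree $1$, Theorem~\ref{main:level} is due to Putman \cite{PutPic} and Sato \cite{Sato}, and Theorem~\ref{main:torelli} to Johnson \cite{Johnson}. The expression of the $\kappa_i$ by trivalent graphs is due to Kawazumi and Morita \cite{KM}. Kupers and Randal-Williams \cite{KRW} computed the stable rational cohomology of $\I_g$ assuming that it is finite-dimensional, and Gaifullin \cite{Gai} recently proved that it is. We use Gaifullin's theorem for the Torelli group, but not for Theorem~\ref{main:level}. The passage to the limit over the level follows Calegari and Emerton \cite{CalE,Cal}. The role of the Bernoulli numbers in symplectic $K$-theory is explained by Feng, Galatius and Venkatesh \cite{FGV}.

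\para{Ingredients of Theorem~\ref{main:structure}}
As in \cite{KRW} and \cite{RW}, we know the base and total space of a fibration and work backward to the fiber. Rationally, one tests the fiber against algebraic representations, using semisimplicity and Borel's vanishing theorem. Modulo $p$ there is no semisimplicity, and we have no advance knowledge that the fiber is built from small representations.

We test instead against the subgroups $\Sp_{2g-2a}\subset\Sp_{2g}$. Their preimages in $\Mod_g$ are partial Torelli groups, whose stable homology is that of an infinite loop space. The key observation is that these tests miss nothing. By the theorem of Putman and Sam, any unexpected homology has a simple quotient containing a vector fixed by $\Sp_{2g-2a}$, with $a$ independent of $g$. Simple modules of $\Sp_{2g}(\F)$ in characteristic $p$ are self-dual, so there is also an unexpected \emph{cohomology} class fixed by $\Sp_{2g-2a}$. The test rules this out.

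\para{Limits of the method}
We obtain nothing in degrees above $p-3$, where the generators $\bw^sV$ stop being summands of tensor powers. The lower bound on $g$ depends only on $p$, but it is not effective, since it comes from a Noetherian property.

\section{Summary of stable homology}\label{sec:summary}

This section sets up notation and records the results about mapping class groups that we use.

\subsection{The two cases}
We treat the two cases of Theorem~\ref{main:structure} together. In the \emph{discrete case}, let $\OO=\Z$ and $\OO_n=\Z$ for all $n\geq1$. In the \emph{completed case}, let $\OO=\Z_p$ and $\OO_n=\Z/p^n$. Put $\GG=\Sp_{2g}(\OO)$, and let $G$ be the kernel of $\GG\to\Sp_{2g}(\F)$. In the completed case all $\GG$-modules are discrete, and cohomology of $\GG$ and its closed subgroups is continuous cohomology.

Let $X_n$ be the classifying space of the kernel of $\Mod_g\to\Sp_{2g}(\OO_n)$. Let $K_n=B\Sp_\infty(\OO_n)^+$, which is simply connected, and let $F_n$ be the fiber of $B\Mod_\infty^+\to K_n$. Then
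\[\HH^t=\colim_n H^t(X_n),\qquad \Phi^t=\colim_nH^t(F_n),\]
and the maps $X_n\to F_n$ give a ring homomorphism $\Phi\to\HH^{\GG}$.

For $a\leq g$, let $A\subset H_1(\Sigma_g;\Z)$ be the homology of the first $a$ handles, and $\Ab\subset V$ its reduction. Set
\[\GG_a=\Sp(A^\perp\otimes\OO)\cong\Sp_{2g-2a}(\OO).\]
``For $g$ large'' means for $g$ above a bound depending on $p$ and on whichever integers, such as $a$, have been fixed.

We will use the following standard continuity property. Let $(Y_n)$ be a tower of connected simple spaces of finite type, such that each $\lim_n\pi_i(Y_n)\otimes\Z_p$ is a finitely generated $\Z_p$-module. Then $\colim_n H^*(Y_n)$ is the cohomology of the homotopy limit of the $p$-completions, whose homotopy groups are these inverse limits. (Use Postnikov towers to reduce to Eilenberg--MacLane spaces.)

\subsection{Twisted Miller--Morita--Mumford classes}
Let $\pi\colon E\to B$ be the universal surface bundle over $B=B\Mod_g(p)$, capped off with a trivial disk bundle. It has a section $\sigma$, and its vertical Euler class $e$ satisfies $\sigma^*e=0$. Each $v\in V$ extends uniquely to a class $\epsilon(v)\in H^1(E)$ with $\sigma^*\epsilon(v)=0$. For $z=z_1\wedge\cdots\wedge z_s\in\bw^sV$, define
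\[\kappa(e^iz)=\pi_!\big(e^i\epsilon(z_1)\cdots\epsilon(z_s)\big)\in H^{2i+s-2}(\Mod_g(p)).\]
In particular $\kappa_i=\kappa(e^{i+1})$. Restricting these classes to $X_n$ gives a $\GG$-equivariant ring homomorphism
\begin{equation}\label{eq:themap}
\Phi\otimes\QQ(V)\longrightarrow\HH .
\end{equation}

This map is compatible with restriction from genus $g+1$ to genus $g$, which acts on $V$ by orthogonal projection. Indeed, if $v$ comes from the added handle, then $\epsilon(v)$ is supported on a trivial subbundle on which $e$ and the old classes vanish.

The following formulas are the mod $p$ form of the contraction formulas of \cite{KM} and \cite{KRW}.

\begin{lemma}\label{lem:contract}
Let $x,y\in H^*(E)$ be homogeneous classes with $\sigma^*x=\sigma^*y=0$. Up to signs that depend only on degrees,
\[\sum_k\pi_!\big(x\,\epsilon(v_k)\big)\,\pi_!\big(\epsilon(v_k^\#)\,y\big)=\pm\pi_!(xy),\qquad
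\sum_k\pi_!\big(x\,\epsilon(v_k)\epsilon(v_k^\#)\big)=\pm\pi_!(xe).\]
\end{lemma}
\begin{proof}
Let $\nu\in H^2(E)$ be dual to the section, so that $\pi_!(\nu x)=\sigma^*x$ and $\sigma^*\nu=0$. The $H^*(B)$-module $H^*(E)$ is free on $1$, the $\epsilon(v_k)$, and $\nu$. The class of the diagonal in $E\times_BE$ is
\[\delta=\nu_1+\nu_2\pm\sum_k\epsilon(v_k)_1\,\epsilon(v_k^\#)_2 .\]
To see this, note that the two sides agree on a fiber, so they differ by terms in $H^2(B)$ and $H^1(B)\cdot\epsilon(v)_i$. These terms vanish, since both sides restrict to $\nu$ on $\sigma\times E$ and on $E\times\sigma$.

Multiplying by $x_1y_2$ and integrating gives the first formula. Restricting $\delta$ to the diagonal gives $\sum_k\epsilon(v_k)\epsilon(v_k^\#)=\pm(e-2\nu)$, and hence the second.
\end{proof}

Let $\HH_{\leq w}$ be the image under \eqref{eq:themap} of the terms of weight $\leq w$. By Lemma~\ref{lem:contract}, a monomial of weight $w$ in which two vectors have been replaced by $\omega$ maps into $\HH_{\leq w-2}$. (A factor with no vectors left is some $\kappa_i$, which comes from $\Phi$.) So we have surjections
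\begin{equation}\label{eq:gr}
\Phi\otimes\Qb_w\longrightarrow\HH_{\leq w}/\HH_{\leq w-1}.
\end{equation}

\subsection{Partial level structures}
Let $Y_n$ be the classifying space of the preimage of $\Sp(A^\perp\otimes\OO_n)$ in $\Mod_g$. Let $\MTSO$ be the Madsen--Tillmann spectrum for oriented surfaces, so that $B\Mod_\infty^+\simeq\Omega^\infty_0\MTSO$ by \cite{MW}. Put
\[Z_n=\Omega^\infty_0\big(\MTSO\wedge B(A\otimes\OO_n)\big).\]

\begin{proposition}\label{pr:partial}
Fix $a$ and $t$.
\begin{enumerate}
\item[(i)] There are maps $Y_n\to B\Mod_\infty^+\times Z_n$, compatible in $n$, whose first coordinate is the evident map. For $g$ large, independently of $n$, they are isomorphisms on cohomology in degrees $\leq t+1$.
\item[(ii)] In degrees $\leq 2p-6$, we have $H^*(B\Mod_\infty^+)=\F[\kappa]$ and $\colim_nH^*(Z_n)=\QQ(\Ab)$. The generators of the latter restrict on $X_n$ to the classes $\kappa(e^iz)$ with $z\in\bw^s\Ab$.
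\end{enumerate}
\end{proposition}
\begin{proof}
(i) The fundamental group of $Y_n$ is the stabilizer of the orthogonal projection $H_1(\Sigma_g;\Z)\to A\otimes\OO_n$. So $Y_n$ is a component of the moduli space of surfaces with a map to $B(A\otimes \OO_n)$ that is constant on the boundary. On this component the map is surjective on $\pi_1$.

Two theorems now apply. By Putman \cite{PutPartial}, adding a trivially marked handle is an isomorphism on homology in a range that tends to infinity with $g$ and depends only on the number of generators of $A\otimes\OO_n$. By Galatius and Randal-Williams \cite[Theorem 1.5]{GRW}, after infinitely many such stabilizations the Pontryagin--Thom map to a component of $\Omega^\infty(\MTSO\wedge B(A\otimes\OO_n)_+)$ is a homology isomorphism. That component is $B\Mod_\infty^+\times Z_n$.

(ii) Since $\colim_n H^*(B(A\otimes\OO_n))=H^*(BA)$, continuity lets us replace $B(A\otimes\OO_n)$ by the torus $BA$. The spectrum $\MTSO\wedge BA_+$ has a bottom cell in dimension $-2$, and its cohomology is the sum of the spaces $e^i\cdot\bw^s\Ab$, in degrees $2i+s-2$. The first $p$-torsion in the stable stems is in degree $2p-3$. So the $p$-local Hurewicz map of this spectrum is an isomorphism in degrees $\leq 2p-6$, and is onto in the next degree.

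Hence the integral classes $\kappa(e^iz)$ of positive degree identify $\Omega^\infty_0(\MTSO\wedge BA_+)$, $p$-locally and in this range, with a product of spaces $K(\Z,d)$. The cohomology of such a product is free graded-commutative in degrees $\leq 2p-2$. The generators with $s=0$ account for $B\Mod_\infty^+$, and the others for $Z_n$.
\end{proof}

\subsection{Finiteness properties}\label{sec:finiteness}
An \emph{SI-module} is a sequence of $\F[\Sp_{2g}(\F)]$-modules $N_g$ with equivariant maps $N_g\to N_{g+1}$, such that the image of $N_a$ in $N_g$ is fixed by the complementary subgroup $\Sp_{2g-2a}(\F)$. It is \emph{finitely generated} if the $N_g$ are finite-dimensional and, for some $a$, the image of $N_a$ generates $N_g$ for all $g\geq a$.

\begin{theorem}[Putman--Sam \cite{PS}]\label{thm:PS}
Submodules of finitely generated SI-modules are finitely generated. For every $t$, the homology groups $H_t$ of $\Mod_g(p)$, and those of the level $p$ subgroup of $\Sp_{2g}(\Z)$, form finitely generated SI-modules.
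\end{theorem}

Call a sequence of modules with restriction maps \emph{cofinite} if, after finitely many terms are discarded, the duals form a finitely generated SI-module. By Theorem~\ref{thm:PS}, this property passes to subquotients and extensions. It is also preserved by tensoring with $V$, because $\Sp_{2g-2a}(\F)$ can move any vector into the first $a+1$ handles.

The sequences $H^t(\Mod_g(p))$ and $H^t(G)$ are cofinite. For $H^t(G)$ in the completed case, this follows from Lazard's computation \cite{Lazard}: for every $m\geq 1$, the level $p^m$ subgroup $G(p^m)\subset\Sp_{2g}(\Z_p)$ has
\begin{equation}\label{eq:lazard}
H^*(G(p^m))=\bw^*\big(\mathfrak{sp}_{2g}(\F)^\vee\big)=\bw^*(\Sym^2V).
\end{equation}

\begin{theorem}[Gaifullin \cite{Gai}]\label{thm:gai}
For $g$ large relative to $t$, the $t$-th integral homology group of the Torelli group of a closed surface of genus $g$ is finitely generated, and symplectic transvections act on it unipotently.
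\end{theorem}

\begin{lemma}\label{lem:pgroup}
Fix $t$. For $g$ large, $H_t(\I_g;\Z)$ is finitely generated. In both of our cases, every nonzero quotient of the $\GG$-module $\HH^t$ has a nonzero $G$-fixed vector.
\end{lemma}
\begin{proof}
In the completed case the second claim holds because $G$ is a pro-$p$ group.

The group $\I_g$ is an extension of the closed Torelli group by the fundamental group of the unit tangent bundle of the closed surface. The homology of that bundle is filtered by subquotients of the homology of the surface. So the Hochschild--Serre spectral sequence transfers the conclusions of Theorem~\ref{thm:gai} to $\I_g$.

In the discrete case, then, a transvection acts on the finite-dimensional space $\HH^t$ with order dividing some $p^r$. The $p^r$-th power of a primitive transvection normally generates the level $p^r$ subgroup of $\Sp_{2g}(\Z)$ \cite{Men}. So $G$ acts through a finite $p$-group.
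\end{proof}

\section{Tensor representations of symplectic groups}\label{sec:reps}

Mapping class groups play no role in this section. We show that the modules $\Qb_w$ behave, in low degrees, as algebraic representations do in characteristic zero.

\subsection{A vanishing theorem}

\begin{definition}
A $\GG_a$-module $N$ is \emph{$d$-acyclic} if $H^i(\GG_a;N/N^{\GG_a})=0$ for all $i\leq d$.
\end{definition}

For $g$ large we have $H^1(\GG_a)=0$, so a $1$-acyclic module has $H^1(\GG_a;N)=0$. Hence, for $d\geq1$, an extension of $d$-acyclic modules is $d$-acyclic, and the corresponding sequence of invariants is exact.

Our main tool is the following theorem. Let $P(S)$ be the category of finitely generated projective modules over a commutative ring $S$, and let $\Alt(M)$ be the group of alternating forms on $M$.

\begin{theorem}[Djament \cite{Dj}]\label{thm:dj}
Let $T$ be a polynomial functor from $P(S)$ to $\F$-vector spaces. There is an isomorphism, natural in $S$ and $T$,
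\[\colim_hH_*\big(\Sp_{2h}(S);T(S^{2h})\big)\cong H_*(\Sp_\infty(S))\otimes\Tor_*^{P(S)}(\F[\Alt],T).\]
The group $\Tor_0$ is the space of stable coinvariants, and the projection to the corresponding summand is induced by the map to the coinvariants.
\end{theorem}

We also use homological stability for $\Sp_{2h}(\OO_n)$ with constant or polynomial coefficients, which holds in a range independent of $n$ \cite[\S5]{RWW}.

\begin{proposition}\label{pr:borel}
Fix $a$ and $w$. For $g$ large, $V^{\otimes w}$ is $(2p-3)$-acyclic. Its $\GG_a$-invariants have the following basis: choose disjoint pairs of tensor factors, insert the invariant tensor $\omega^\perp$ of $\Ab^\perp$ in each pair, and put basis vectors of $\Ab$ in the remaining factors.
\end{proposition}
\begin{proof}
As a $\GG_a$-module, $V^{\otimes w}$ is a sum of tensor powers of $\Ab^\perp$. So we may take $a=0$.

Let $S=\OO_n$ and $U(M)=M/pM$. We compute the Tor groups of Theorem~\ref{thm:dj} for $T=U^{\otimes w}$. By the adjunction between direct sum and diagonal, they are the Tor groups over $P(S)^w$ of $U(M_1)\otimes\cdots\otimes U(M_w)$ against
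\[\F[\Alt(M_1\oplus\cdots\oplus M_w)]=\bigotimes_i\F[\Alt(M_i)]\otimes\bigotimes_{i<j}\F[\Hom(M_i,M_j^\vee)].\]
Each factor is the sum of a constant functor and its augmentation ideal. Expanding gives one summand for each graph on $\{1,\ldots,w\}$, with loops allowed.

Tor against an additive functor vanishes on constant functors. By Pirashvili's lemma, it also vanishes on tensor products of two functors that vanish at $0$. So a graph contributes only if each vertex lies on exactly one edge or loop. By the K\"unneth formula, its contribution is a tensor product over its edges and loops.

A loop contributes zero: the natural automorphism $-1$ acts trivially on $\Alt$ and by $-1$ on $U$. For an edge, $\F[\Hom(M_i,M_j^\vee)]$ is representable as a functor of $M_i$. So an edge contributes
\[\Tor_*^{P(S)}\big(U(-^\vee),U\big)=\THH_*(S;\F)=\pi_*\big(H\F\wedge_{H\F\wedge HS}H\F\big),\]
where the first equality is \cite{PW}.

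For $S=\Z$, the groups $\pi_i(H\F\wedge H\Z)$ vanish for $0<i<2p-2$. So the edge contributes $\F$ in degree $0$ and nothing in degrees $1,\ldots,2p-2$. For $S=\Z/p^n$ the same holds in the inverse limit over $n$. Indeed, the tower $\pi_*(H\F\wedge H\Z/p^n)$ is pro-isomorphic to $\pi_*(H\F\wedge H\Z)$.

Now apply stability and dualize. We find that the map
\[H^i(\GG)\otimes(V^{\otimes w})^{\GG}\to H^i(\GG;V^{\otimes w})\]
is an isomorphism for $i\leq 2p-2$. This gives $(2p-3)$-acyclicity. We also find that the dimension of the invariants is the number of perfect matchings of $\{1,\ldots,w\}$. The tensors attached to these matchings are independent for $g$ large, so they form a basis.
\end{proof}

\subsection{Traceless quotients}

\begin{proposition}\label{pr:traceless}
Fix $a$, and let $u\leq p-3$. For $g$ large, the degree $u$ part $\Qb^u_w$ of $\Qb_w$ has a resolution of length at most $3u/2$ by sums of summands of tensor powers of $V$. It is $\lfloor 2p-3-3u/2\rfloor$-acyclic, and the map $\QQ^u_w(\Ab)\to(\Qb^u_w)^{\GG_a}$ is an isomorphism.
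\end{proposition}
\begin{proof}
Every generator of $\QQ(V)$ has weight at most three times its degree, so we may assume $w\leq 3u$. A monomial of degree $u$ has at most $u<p$ factors, and each lies in some $\bw^sV$ with $s\leq u+2<p$. Its group of symmetries therefore has order prime to $p$. So
\[\QQ^u_w(V)=V^{\otimes w}\otimes_{\F[S_w]}P\qquad\text{and}\qquad \Qb^u_w=N\otimes_{\F[S_w]}P\]
for a projective $\F[S_w]$-module $P$. Here $N$ is the quotient of $V^{\otimes w}$ by all insertions of $\omega$. It suffices to treat $N$, equivariantly for $S_w$.

Consider the polynomial ring $\Sym(V\otimes\F^w)$. For $i<j$ it contains a quadric $\omega_{ij}$, obtained by placing $\omega$ in the $i$-th and $j$-th copies of $V$. For $g\geq\binom w2$ these quadrics form a regular sequence. To see this, assign a different handle to each pair $i<j$, and choose a monomial order in which the leading term of $\omega_{ij}$ comes from that handle. The leading terms are then pairwise coprime.

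Let $C_\bullet$ be the part of the Koszul complex on the $\omega_{ij}$ that has degree one in each copy of $V$. It is an $S_w$-equivariant resolution of $N$, and $C_j$ is a sum of copies of $V^{\otimes(w-2j)}$.

By Proposition~\ref{pr:borel}, the subcomplex $C_\bullet^{\GG_a}$ is the multilinear part of another Koszul complex. The ring is now $\Sym(\Ab\otimes\F^w)[\omega^\perp_{ij}]$, with the $\omega_{ij}^\perp$ as new variables, and the sequence is $\omega^\perp_{ij}+\omega^{\Ab}_{ij}$. This sequence is regular, with quotient $\Sym(\Ab\otimes\F^w)$. So $C_\bullet^{\GG_a}$ is a resolution of $\Ab^{\otimes w}$.

The quotient complex $C_\bullet/C_\bullet^{\GG_a}$ therefore has
\[H_1=\ker(\Ab^{\otimes w}\to N),\qquad H_0=\coker(\Ab^{\otimes w}\to N),\]
and no other homology. It has length at most $w/2$, and its terms have no $\GG_a$-cohomology in degrees $\leq 2p-3$. So its hypercohomology vanishes in degrees $\leq 2p-3-w/2$, which is a positive number. In degree $-1$ this says that the trivial module $H_1$ is zero. In the remaining degrees it says that $N/\Ab^{\otimes w}$ has no cohomology. In particular $N^{\GG_a}=\Ab^{\otimes w}$.
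\end{proof}

We will use this bound in the form
\begin{equation}\label{eq:range}
u\leq t\leq p-3\quad\Longrightarrow\quad \Qb^u_w\text{ is }(t+1-u)\text{-acyclic},
\end{equation}
which holds because $t+u/2\leq\frac32(p-3)\leq 2p-4$.

\subsection{Fixed vectors}

\begin{lemma}\label{lem:simple}
\begin{enumerate}
\item[(i)] Every simple $\F[\Sp_{2g}(\F)]$-module is self-dual.
\item[(ii)] If $w\leq a$, then every nonzero subquotient of a sum of copies of $V^{\otimes w}$ contains a nonzero vector fixed by $\GG_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Steinberg's theorems \cite{St}, the simple modules are the restrictions of the simple algebraic representations $L(\lambda)$ with $\lambda$ a restricted dominant weight. These are self-dual because the Weyl group contains $-1$. This proves (i).

For (ii), regard dominant weights as partitions. The algebraic composition factors of $V^{\otimes w}$ are modules $L(\lambda)$ with $|\lambda|\leq w$. Suppose $\lambda=\lambda_0+p\lambda_1$, with $\lambda_0$ restricted and $\lambda_1\neq 0$. By Steinberg's tensor product theorem, $L(\lambda)$ restricts to the finite group as $L(\lambda_0)\otimes L(\lambda_1)$. The algebraic composition factors of this product have size at most $|\lambda_0|+|\lambda_1|<|\lambda|$.

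By induction, every composition factor for the finite group is an $L(\lambda)$ with $\lambda$ restricted and $|\lambda|\leq w$. Such a partition has at most $a$ parts, so the highest weight vector is fixed by $\Sp_{2g-2a}$. Apply this to a simple submodule of the given subquotient.
\end{proof}

\section{The cohomology of the fiber}\label{sec:main}

\para{An outline of the proof of Theorem~\ref{main:structure}}
We must show that in each degree $t\leq p-3$, for $g$ large, the map \eqref{eq:themap} is onto and the maps \eqref{eq:gr} are injective. This is clear for $t=0$. Fix $t$ with $1\leq t\leq p-3$, and assume it in all lower degrees. There are three steps.
\begin{enumerate}
\item We compute the $\GG_a$-invariants of $\HH^t$, for every fixed $a$.
\item An extra relation would give an extra relation among these invariants. So \eqref{eq:gr} is injective.
\item An extra class would give an extra invariant. So \eqref{eq:themap} is onto.
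\end{enumerate}

\subsection{Invariants}

\begin{proposition}\label{pr:invariants}
Fix $a$. For $g$ large, the map $(\Phi\otimes\QQ(\Ab))^t\to(\HH^t)^{\GG_a}$ is an isomorphism.
\end{proposition}
\begin{proof}
Write $\varphi^u\colon(\Phi\otimes\QQ(\Ab))^u\to\HH^u$ for the map in degree $u$. Combine the inductive hypothesis with Proposition~\ref{pr:traceless} and \eqref{eq:range}. We find that for $u<t$,
\begin{equation}\label{eq:lower}
\varphi^u\text{ is injective},\qquad H^s(\GG_a;\coker\varphi^u)=0\quad\text{for }s\leq t+1-u.
\end{equation}

Let $\Gamma_n=\Sp(A^\perp\otimes\OO_n)$, so that there is a fibration $X_n\to Y_n\to B\Gamma_n$. Let $F_n\to Y'_n\to B\Gamma_n$ be the pullback of the fibration $B\Mod_\infty^+\to K_n$ along $B\Gamma_n\to K_n$. The evident map $Y_n\to Y_n'$ and the map $Y_n\to Z_n$ of Proposition~\ref{pr:partial} give a map of fibrations over $B\Gamma_n$:
\[\begin{array}{ccccc}
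X_n&\longrightarrow&Y_n&\longrightarrow&B\Gamma_n\\
\downarrow&&\downarrow&&\|\\
F_n\times Z_n&\longrightarrow&Y'_n\times Z_n&\longrightarrow&B\Gamma_n .
\end{array}\]

By stability for symplectic groups, $Y'_n\to B\Mod_\infty^+$ is an isomorphism on cohomology in degrees $\leq t+1$ for $g$ large. By Proposition~\ref{pr:partial}(i), the same is then true of the middle vertical map. Take the relative Serre spectral sequence and pass to the colimit over $n$. We obtain a spectral sequence
\[E_2^{s,u}=H^s(\GG_a;C^u),\qquad C^u=\colim_nH^u(F_n\times Z_n,\,X_n),\]
which converges to zero in total degrees $\leq t+1$. By Proposition~\ref{pr:partial}(ii), the map on the cohomology of the fibers is $\varphi^u$ for $u\leq t$. So for $u\leq t$ there are exact sequences
\begin{equation}\label{eq:Cu}
0\to\coker\varphi^{u-1}\to C^u\to\ker\varphi^u\to0,
\end{equation}
and there is an injection $\coker\varphi^t\to C^{t+1}$.

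By \eqref{eq:lower}, we have $E_2^{s,u}=0$ whenever $u<t$ and $s+u\leq t+2$. So $E_2^{0,t}$ survives to $E_\infty$, and must be zero. The action on $\ker\varphi^t$ is trivial, so \eqref{eq:Cu} now embeds $\ker\varphi^t$ in $H^1(\GG_a;\coker\varphi^{t-1})=0$. Thus $\varphi^t$ is injective.

It follows that $C^t=\coker\varphi^{t-1}$, so $E_2^{s,t}=0$ for $s\leq2$. Therefore $E_2^{0,t+1}$ also survives to $E_\infty$, and must be zero. Hence $\coker\varphi^t$ has no nonzero invariants, and every invariant of $\HH^t$ lies in the image of $\varphi^t$.
\end{proof}

\subsection{There are no other relations}

\begin{proposition}\label{pr:norelations}
For $g$ large, the maps \eqref{eq:gr} are isomorphisms in degree $t$.
\end{proposition}
\begin{proof}
Only weights $w\leq 3t$ occur. Take $a=3t$ and use induction on $w$.

By induction, $\HH^t_{\leq w-1}$ is an iterated extension of the modules $(\Phi\otimes\Qb_{w'})^t$ with $w'<w$. These are $1$-acyclic. So by Proposition~\ref{pr:traceless}, the $\GG_a$-invariants of $\HH^t_{\leq w-1}$ are the image of $\bigoplus_{w'<w}(\Phi\otimes\QQ_{w'}(\Ab))^t$.

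Suppose that \eqref{eq:gr} has a nonzero kernel in degree $t$. By Lemma~\ref{lem:simple}(ii), the kernel contains a nonzero invariant. By Proposition~\ref{pr:traceless}, this invariant comes from a nonzero element $z\in(\Phi\otimes\QQ_w(\Ab))^t$. The image of $z$ in $\HH^t$ is an invariant of $\HH^t_{\leq w-1}$. So it is also the image of an element of $\Phi\otimes\QQ(\Ab)$ of weight less than $w$. This contradicts the injectivity in Proposition~\ref{pr:invariants}.
\end{proof}

\subsection{There are no other classes}
Let $J\subset\HH^t$ be the image of \eqref{eq:themap}, and let $N=\HH^t/J$. As $g$ varies, these modules are compatible with restriction. The group $G$ acts trivially on $J$.

\begin{lemma}\label{lem:cofinite}
The sequence $N^G$ is cofinite.
\end{lemma}
\begin{proof}
In both cases there is a Hochschild--Serre spectral sequence
\[E_2^{s,u}=H^s(G;\HH^u)\Longrightarrow H^{s+u}(\Mod_g(p)),\]
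compatible with restriction in $g$. Its terms are dual to SI-modules, since mapping classes supported on the added handles commute with $\Mod_g$.

For $u<t$ and $g$ large, $\HH^u$ is a quotient of a fixed sum of tensor powers of $V$. So $E_2^{s,u}=H^s(G)\otimes\HH^u$ is cofinite, by \S\ref{sec:finiteness}. The term $E_2^{0,t}=(\HH^t)^G$ has a finite filtration. One graded piece is a quotient of $H^t(\Mod_g(p))$, and the others are subquotients of the terms $E_2^{r,t+1-r}$ with $r\geq 2$. Hence $(\HH^t)^G$ is cofinite.

The lemma now follows from the exact sequence
\[(\HH^t)^G\to N^G\to H^1(G)\otimes J,\]
whose last term is also cofinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:structure}]
By Proposition~\ref{pr:norelations}, it remains to show that $N=0$ for $g$ large. By Lemma~\ref{lem:cofinite}, there is an integer $a$ such that for all large $g$, the module $(N^G)^\vee$ is generated by vectors fixed by $\GG_a$. Fix this $a$, and let $g$ be large.

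Suppose that $N\neq0$. Then $N^G\neq 0$ by Lemma~\ref{lem:pgroup}. Let $L$ be a simple quotient of the $\Sp_{2g}(\F)$-module $(N^G)^\vee$. Some generator has nonzero image in $L$, so $L^{\GG_a}\neq 0$. By Lemma~\ref{lem:simple}(i), we have $L\cong L^\vee\subset N$. Thus $N^{\GG_a}\neq0$.

On the other hand, $J$ is $1$-acyclic by Proposition~\ref{pr:norelations} and \eqref{eq:range}, so $H^1(\GG_a;J)=0$. Hence $(\HH^t)^{\GG_a}\to N^{\GG_a}$ is onto. But $(\HH^t)^{\GG_a}\subset J$ by Proposition~\ref{pr:invariants}, so $N^{\GG_a}=0$. This contradiction completes the induction.
\end{proof}

\section{Application to congruence subgroups and the Torelli group}

\subsection{The ring structure}\label{sec:ring}
By Lemma~\ref{lem:contract}, the map $a\wedge b\wedge c\mapsto\kappa(a\wedge b\wedge c)$ sends $D(a,b,c,d)$ to $\pm\kappa(a\wedge b\wedge c\wedge d)$. This class is alternating in $a,b,c,d$, so we obtain an equivariant ring homomorphism
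\[R\to H^*(\Mod_g(p)).\]

We now lift all of the classes $\kappa(e^iz)$ to $R$. Consider a trivalent tree with $r\geq3$ leaves, labeled by vectors. Put $\omega$ on each internal edge, and multiply together the elements of $\bw^3V$ at the vertices. The result is an element of $R^{r-2}$, defined up to a sign that does not depend on the labels.

The defining relation of $R$ says that a Whitehead move changes this element only by a sign. Any two trees with the same labeled leaves are related by Whitehead moves. So up to sign we get a single multilinear function $D_r$. It is alternating, because any two leaves can be made to meet at a vertex.

Suppose $z\in\bw^sV$ and $2i+s>2$. Insert $z$ and $i$ copies of $\omega$ into $D_{s+2i}$. By Lemma~\ref{lem:contract}, the result maps to $\pm\kappa(e^iz)$, and after fixing the sign we take it as our lift. The case $s=0$ makes $R$ an $\F[\kappa]$-algebra.

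\begin{proposition}\label{pr:ring}
In both cases, for $g$ large, the map $R\otimes_{\F[\kappa]}\Phi\to\HH$ is an isomorphism in degrees $\leq p-3$.
\end{proposition}
\begin{proof}
The lifts give a factorization of \eqref{eq:themap} as
\[\Phi\otimes\QQ(V)\to R\otimes_{\F[\kappa]}\Phi\to\HH.\]
The first map is onto, because $R$ is generated by $\bw^3V$. Inserting $\omega$ into two arguments of a monomial either joins two trees or adds a copy of $\omega$ to one tree. In either case the result is, up to sign, a product of lifts of total weight two less.

So the middle ring has a filtration whose graded pieces are quotients of the $\Phi\otimes\Qb_w$. By Theorem~\ref{main:structure}, the second map is onto in degrees $\leq p-3$, and its source has dimension at most that of its target.
\end{proof}

\subsection{Congruence subgroups}
We work in the completed case. To pass from the limit to a finite level, we need to know that stable classes die on congruence subgroups. For this we use the following local statement.

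\begin{lemma}\label{lem:local}
Let $h\geq2$, and let $U$ be the level $p$ subgroup of $\SL_h(\Z_p)$. The restriction map $H^r(\SL_{2h}(\Z_p))\to H^r(U)$ on continuous cohomology is zero for all $r>0$.
\end{lemma}
\begin{proof}
Let $\mathfrak{P}$ be the set of block matrices $\left(\begin{smallmatrix}pa&b\\pc&pd\end{smallmatrix}\right)$ with $a,b,c,d\in M_h(\Z_p)$. Put $I=\SL_{2h}(\Z_p)\cap(1+\mathfrak{P})$, which contains $U$. We show that $H_r(U)\to H_r(I)$ is zero.

Give an element of $I$ valuation $i/2$ if it lies in $1+\mathfrak{P}^i$ but not in $1+\mathfrak{P}^{i+1}$. This is a $p$-valuation, since $\frac12>\frac1{p-1}$. By Lazard \cite{Lazard}, it induces a complete filtration of $\F[[I]]$ whose associated graded ring is the enveloping algebra of a graded Lie algebra $\mathfrak{g}=\mathfrak{g}_{1/2}\oplus\mathfrak{g}_1$.

Here $\mathfrak{g}_{1/2}$ consists of the pairs $(b,c)$ modulo $p$. The summand $\mathfrak{g}_1$ is central, and consists of the pairs $(a,d)$ modulo $p$ with total trace zero. The bracket is $[(b,0),(0,c)]=(bc,-cb)$, and these elements span $\mathfrak{g}_1$.

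It follows that $H_r(\mathfrak{g})$ vanishes in gradings $\geq r$. Indeed, the only $r$-chains in these gradings are $\bw^r\mathfrak{g}_1$. Each of them is a boundary, because
\[[x,x']\wedge y_2\wedge\cdots\wedge y_r=\pm\partial(x\wedge x'\wedge y_2\wedge\cdots\wedge y_r)\qquad(y_i\in\mathfrak{g}_1).\]
By successive approximation, every $r$-cycle of filtration $\geq r$ in the completed normalized bar complex of $I$ is a boundary. All elements of $U$ have valuation $\geq1$, so every $r$-cycle coming from $U$ has filtration $\geq r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:level}]
We first compute $\Phi$. Let $K$ be the homotopy limit of the $p$-completions of the $K_n$. The Witt groups of $\Z/p^n$ are $2$-primary torsion. So by Karoubi \cite{Kar}, the $p$-part of $\pi_iK_n$ is the summand of the $p$-part of $K_i(\Z/p^n)$ on which duality acts trivially.

The inverse limit of the $p$-parts of the groups $K_i(\Z/p^n)$ is $K_i(\Z_p;\Z_p)$ \cite{HM}. For $0<i<2p-3$, this is zero if $i$ is even. It is $\Z_p$ if $i=2j-1$, with duality acting by $(-1)^j$ \cite{BM}. So in this range $\pi_iK$ is $\Z_p$ for $i\equiv3\pmod 4$ and zero otherwise.

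In degrees $\leq p-2$, then, $H^*(K)$ is an exterior algebra on classes $y_3,y_7,\ldots$. These may be taken to be restricted from $\colim_nH^*(\SL_\infty(\Z/p^n))$. In degrees $\leq p-3$, the ring $H^*(\Omega K)$ is polynomial on their loop suspensions.

By Proposition~\ref{pr:partial}(ii), the class $y_{j+1}$ vanishes on $B\Mod_\infty^+$. So for large $n$ it lifts to a relative class
\[\widetilde y_{j+1}\in H^{j+1}(K_n,B\Mod_\infty^+).\]
Restricting this class to a point of $K_n$ gives a class $x_j\in\Phi^j$, which restricts on $\Omega K$ to the loop suspension of $y_{j+1}$. By Leray--Hirsch, $\Phi=\F[\kappa]\otimes\F[x_2,x_6,\ldots]$ in degrees $\leq p-3$. Proposition~\ref{pr:ring} now gives
\[\HH=R\otimes\F[x_2,x_6,\ldots]\qquad\text{in degrees }\leq p-3.\]

Fix $q=p^m$. The group $G(q)$ acts trivially on this ring. So by \eqref{eq:lazard}, in rows $u\leq p-3$ the Hochschild--Serre spectral sequence has the form
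\[E_2^{s,u}=\bw^s(\Sym^2V)\otimes\HH^u\Longrightarrow H^{s+u}(\Mod_g(q)).\]
The classes of $R$ come from $\Mod_g(q)$, so they survive.

For the classes $x_j$, pull $\widetilde y_{j+1}$ back to the pairs $\big(B(G(q)/G(p^n)),B\Mod_g(q)\big)$, and pass to the colimit over $n$. This gives a $\GG$-invariant relative class, whose image in $H^{j+1}(G(q))$ is the restriction of $y_{j+1}$. That restriction is zero, by Lemma~\ref{lem:local} with $h=2g$. So the relative class is the coboundary of some $\widetilde x_j\in H^j(\Mod_g(q))$, and $\widetilde x_j$ maps to $x_j\in\HH^j$.

Thus every class of total degree $\leq p-3$ survives, and the algebra homomorphism
\[R\otimes\bw^*(\Sym^2V)\otimes\F[\widetilde x_2,\widetilde x_6,\ldots]\to H^*(\Mod_g(q))\]
is an isomorphism in these degrees.

It remains to choose $\widetilde x_j$ invariant. The possible choices form a $\GG$-stable coset of $H^j(G(q))=\bw^j(\Sym^2V)$. Since $j<p$, this module is a summand of $V^{\otimes2j}$. So $H^1(\GG;\bw^j\Sym^2V)=0$ by Proposition~\ref{pr:borel}, and the coset contains an invariant element.
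\end{proof}

\subsection{The Torelli group}
The first assertion of Theorem~\ref{main:torelli} is the discrete case of Proposition~\ref{pr:ring}. For the rest we need the homotopy groups of $F$.

\begin{lemma}\label{lem:F}
Localize at $p$, and let $i\leq p-3$.
\begin{enumerate}
\item[(i)] If $i=4j$, then $\pi_iF\cong\Z_{(p)}$, and $\kappa_{2j}$ takes a unit value on its generator.
\item[(ii)] If $i=4j-3$, then $\pi_iF$ is finite, and is nonzero exactly when $p$ divides $B_{2j}$.
\item[(iii)] Otherwise $\pi_iF=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in positive degrees $\leq p-2$. By the proof of Proposition~\ref{pr:partial}, $\pi_{2l}(B\Mod_\infty^+)=\Z_{(p)}$, with $\kappa_l$ a unit on the generator, and the odd homotopy groups vanish.

By \cite[\S3]{FGV}, the homotopy of $B\Sp_\infty(\Z)^+$ is the sum of two parts. The first is the part of $K_*(\Z)$ on which duality acts trivially. The second is $\pi_*BU$ in degrees $\equiv2\pmod 4$, and the projection to it classifies the Hodge bundle. In our range the first part consists only of the finite groups $K_{4j-2}(\Z)_{(p)}$. The order of such a group is the $p$-part of $B_{2j}$ \cite[\S VI.10]{Wei}. So the only nonzero homotopy groups are
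\[\pi_{4j-2}\,B\Sp_\infty(\Z)^+=K_{4j-2}(\Z)_{(p)}\oplus\Z_{(p)}.\]

Mumford's formula \cite{Mum} says that the Hodge bundle has $\mathrm{ch}_{2j-1}=\frac{B_{2j}}{(2j)!}\kappa_{2j-1}$. So the map from $\pi_{4j-2}(B\Mod_\infty^+)$ to the second summand is multiplication by $B_{2j}$, up to a unit. The map on $\pi_{4j-2}$ is therefore injective with finite cokernel, and is onto exactly when $p$ does not divide $B_{2j}$. Now use the long exact sequence of the fibration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:torelli}]
Suppose that $k\leq p-3$ and that $p$ divides no $B_{2j}$ with $4j-3\leq k$. By Lemma~\ref{lem:F}, the classes $\kappa_{2j}$ identify the $k$-th Postnikov stage of $F$, localized at $p$, with $\prod_{4j\leq k}K(\Z_{(p)},4j)$. So in degrees $\leq k$ we have $H^*(F)=\F[\kappa_2,\kappa_4,\ldots]$. The classes $\kappa_{2j-1}$ vanish on $F$ for degree reasons. Hence $R\otimes_{\F[\kappa]}H^*(F)=R/(\kappa_1,\kappa_3,\ldots)$ in these degrees.
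\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:torsion}]
By Lemma~\ref{lem:pgroup}, the integral homology groups in question are finitely generated.

Suppose that $p$ divides no $B_{2j}$ with $4j-3\leq k$. By Theorem~\ref{main:torelli}, the ring $H^*(\I_g)$ is generated in degrees $\leq k$ by the classes $\kappa(a\wedge b\wedge c)$. On the Torelli group the classes $\epsilon(v)$ are defined over $\Z$, so these generators are reductions of integral classes. Thus $H^i(\I_g;\Z)\to H^i(\I_g;\F)$ is onto for $i\leq k$. It follows that $H^{i+1}(\I_g;\Z)$, and hence $H_i(\I_g;\Z)$, has no $p$-torsion for $i\leq k$.

Conversely, let $j$ be least such that $p$ divides $B_{2j}$, and suppose that $4j-3\leq k$. The $p$-localized Postnikov stage of $F$ below degree $4j-3$ is a product of spaces $K(\Z_{(p)},4l)$. Its homology vanishes in degrees $4j-3$ and $4j-2$. So
\[H_{4j-3}(F;\Z_{(p)})\cong\pi_{4j-3}(F)_{(p)},\]
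which is finite and nonzero by Lemma~\ref{lem:F}. Therefore $H^{4j-2}(F;\Z)$ contains a class $\theta$ of $p$-power order whose reduction modulo $p$ is nonzero.

Since $4j-2\leq p-3$, the weight zero part of Theorem~\ref{main:structure} says that $H^{4j-2}(F)\to H^{4j-2}(\I_g)$ is injective. So $\theta$ pulls back to a nonzero class of $p$-power order in $H^{4j-2}(\I_g;\Z)$. Hence $H_{4j-3}(\I_g;\Z)$ has $p$-torsion. By the first part of the proof, there is none in lower degrees.
\end{proof}

\end{document}
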